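# Sharp interface limit of coarse-grained thermo-capillary flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** The coupled Cahn–Hilliard and Navier–Stokes equations (Model H) are studied in an imposed temperature field, in two and three dimensions. We prove that, as the interfacial width vanishes at fixed mobility, weak solutions converge to the solution of a moving boundary problem for as long as the latter is smooth. Local equilibrium is not assumed, and neither the temperature variation nor the Reynolds number has to be small. The limit depends on how the capillary force is written. The divergence of the capillary stress gives the Laplace and Marangoni forces. The usual coupling $\mu\nabla\varphi$ gives no tangential surface force at all. The consequences are worked out for a fluid layer, a migrating drop and a coarsening mixture.

## I. INTRODUCTION

In the macroscopic theory of two-phase flow, a temperature gradient acts through a boundary condition: the shear stress jumps across the interface by the tangential derivative of the surface tension. A coarse-grained theory such as Model H [1] imposes no condition there, and the jump has to emerge as the interface becomes thin. Jasnow and Viñals [2] argued that it does. Their argument was heuristic. It assumed that the order parameter stays close to a local equilibrium profile, and they called for a systematic analysis.

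Bhagavatula, Jasnow and Ohta [3] derived interface equations under the same assumption and found an additional force, which they regarded as a mesoscopic correction. Formal limits of other non-isothermal models are given in Ref. [4], and existence results at fixed width in Ref. [5]. We know of no proof that the solutions of a diffuse interface model converge to a flow with Marangoni stress.

Even at uniform temperature the rigorous theory is incomplete. Without flow, convergence to the Mullins–Sekerka problem was proved by Alikakos, Bates and Chen [6], and in a weak (varifold) sense by Chen [7]. Dong [8] has recently obtained optimal rates. With flow, convergence to varifold solutions is known [9], and Abels and Marquardt [10] proved convergence to smooth solutions for two-dimensional Stokes flow and short times. The corresponding statement for Model H itself is described in Ref. [11] as open for more than two decades. For wells that vary in space, Ganedi, Marveggio and Stinson [12] treated the Allen–Cahn equation without flow, assuming convergence of the energy.

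Here we prove convergence for Model H, with inertia, in two and three dimensions. The temperature is any smooth field below the critical value, and the isothermal problem is a special case. The result holds on the whole interval on which the limit problem has a smooth solution. It requires only that the initial order parameter, velocity and free energy converge. It also corrects the conclusion of Ref. [2]: the Marangoni stress appears only if a further term is added to $\mu\nabla\varphi$.

The proof uses the relative energy of Ref. [13]. From the weak–strong uniqueness theorem for Mullins–Sekerka flow [14] we take the separate treatment of times of large dissipation, and the idea of adapting a comparison potential to the actual interface. A corrected dissipation like ours appears in Ref. [8]. There are three further ingredients:

- a trace inequality on the diffuse interface, which bounds the work of the Marangoni force;
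- a construction of the comparison potential from a lower density bound alone;
- an estimate of the velocity in two norms, which accommodates the jump in its gradient.

Section II contains the model, the theorem and its proof. Section III applies the limit equations to layers and drops, and Section IV treats phase separation. Section V concludes. Three estimates at fixed time are proved in the Appendix.

## II. COARSE-GRAINED MODEL

### A. Formulation

The fluid fills the laterally periodic cell $\Omega=\mathbb T^2\times(-L,L)$ between two plates. Two-dimensional flows are included as solutions independent of $x_2$. The distance below the critical temperature is a given smooth function $\tau(x)>0$ on $\bar\Omega$. We write

$$m=\sqrt\tau,\qquad a=\nabla\ln m,\qquad W=\tfrac14(\varphi^2-\tau)^2,\qquad q=\frac{\partial_\tau W}{\epsilon}=\frac{\tau-\varphi^2}{2\epsilon}.$$

The equations are

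$$\partial_t\varphi+v\cdot\nabla\varphi=\nabla^2\mu,\qquad \mu=-\epsilon\nabla^2\varphi+\epsilon^{-1}\varphi(\varphi^2-\tau),\tag{1}$$

$$\mathrm{Re}\,(\partial_tv+v\cdot\nabla v)=-\nabla p+\nabla^2v+f,\qquad \nabla\cdot v=0,\tag{2}$$

$$f=\mu\nabla\varphi+\theta\,q\nabla\tau,\qquad\theta\in\{0,1\}.\tag{3}$$

On the plates $v=0$ and $\partial_3\varphi=\partial_3\mu=0$. The case $\theta=0$ is the model of Ref. [2] with capillary number $\epsilon^2$, after lengths are multiplied by $\epsilon$ and times by $\epsilon^3$. We let $\epsilon\to0$ at fixed $\mathrm{Re}>0$, so that surface tension, viscosity and mobility stay finite.

Set $u=\varphi/m$, $P=\sqrt\epsilon\,\nabla\varphi$ and $b=\sqrt{2W/\epsilon}$. The free energy and the capillary stress are

$$E_\epsilon=\int e,\qquad e=\tfrac12(|P|^2+b^2),\qquad \Pi=eI-P\otimes P .$$

Differentiation gives

$$\nabla\cdot\Pi=\mu\nabla\varphi+q\nabla\tau.\tag{4}$$

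Thus $\theta=1$ is the momentum-conserving form of the force. Both forms occur in Ref. [2]. The model and its analysis use $\theta=0$, while the stream function equation, as printed, corresponds to $\theta=1$.

Multiplying the expression for $\mu$ by $\varphi$ gives

$$q\nabla\tau=a\left[2e+b^2-\mu\varphi-\epsilon\nabla\cdot(\varphi\nabla\varphi)\right].\tag{5}$$

By (4) and (5), for every vector field $X$ tangent to the plates,

$$\int u\,\nabla\cdot(m\mu X)=\int\left[\Pi:\nabla X+(2e+b^2)\,a\cdot X+\epsilon\varphi\nabla\varphi\cdot\nabla(a\cdot X)\right].\tag{6}$$

We write $\|\cdot\|$ for the norm of $L^2(\Omega)$, and $L^2H^1$ for $L^2(0,T;H^1(\Omega))$, and so on. A *weak solution* satisfies (1)–(3) weakly, with $\varphi\in C^0H^1\cap L^2H^2$, $\mu\in L^2H^1$ and $v\in L^\infty L^2\cap L^2H^1_0$. It obeys

$$\frac{dE_\epsilon}{dt}=\int(\varphi v-\nabla\mu)\cdot\nabla\mu,\tag{7}$$

and $v$ obeys Leray's energy inequality with force $f$, starting from time zero and from almost every later time. This is the usual class for Model H [15]; at fixed $\epsilon$ the term $q\nabla\tau$ is of lower order.

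### B. Sharp interface limit

The surface tension is $\sigma=\frac{2\sqrt2}{3}m^3$, so that $\nabla\sigma=3\sigma a$. Let a surface $\Sigma(t)$ separate the phases $\bar\chi=\pm1$. Its normal $n$ points into the $(+)$ phase, $V$ is its normal velocity, and $\delta_\Sigma$ is its surface measure. Brackets denote the $(+)$ value minus the $(-)$ value. The limit problem consists of

$$\begin{aligned}&\nabla^2\bar\mu=\bar\chi\,\bar v\cdot\nabla m&&\text{off }\Sigma,\\ &2m\bar\mu=-\sigma\nabla\cdot n-\partial_n\sigma,\qquad 2m(\bar v\cdot n-V)=[\partial_n\bar\mu]&&\text{on }\Sigma,\end{aligned}\tag{8}$$

the same conditions on the plates, and Eq. (2) for $\bar v$ with the force

$$\bar f=\begin{cases}\big(\nabla_\Sigma\sigma-\sigma(\nabla\cdot n)n\big)\delta_\Sigma,&\theta=1,\\[2pt] -\big(\sigma\nabla\cdot n+\partial_n\sigma\big)n\,\delta_\Sigma+\bar\chi\bar\mu\nabla m,&\theta=0.\end{cases}\tag{9}$$

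We call a solution *smooth* on $[0,T]$ if $\Sigma(t)$ is a nonempty, smoothly moving closed surface that avoids the plates, $\bar v$ and $\bar\mu$ are continuous, and all fields are smooth up to $\Sigma$ from either side. The surface may have several components.

**Theorem.** *Let $\mathrm{Re}>0$ and $\theta\in\{0,1\}$, and let the limit problem have a smooth solution on $[0,T]$. Let $(\varphi_\epsilon,\mu_\epsilon,v_\epsilon)$ be any weak solutions such that, as $\epsilon\to0$,*

$$\varphi_\epsilon(0)\to m\bar\chi(0)\ \text{in }L^1,\qquad v_\epsilon(0)\to\bar v(0)\ \text{in }L^2,\qquad E_\epsilon(0)\to\int_{\Sigma(0)}\sigma .$$

*Then*

$$\varphi_\epsilon\to m\bar\chi\ \text{in }C^0L^4,\qquad v_\epsilon\to\bar v\ \text{in }L^\infty L^2\cap L^2H^1,\qquad\mu_\epsilon\rightharpoonup\bar\mu\ \text{in }L^2H^1 .$$

*Moreover $f_\epsilon\to\bar f$ as distributions, and for every $t\in[0,T]$ the stress $\Pi_\epsilon(t)$ converges weakly as a measure to $\sigma(I-n\otimes n)\delta_{\Sigma(t)}$.*

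For $\theta=0$ the surface force in (9) is purely normal. The argument of Ref. [2] differentiates the excess free energy along the interface through its dependence on $\varphi$ only. It omits the explicit dependence on $\tau$. That is the term $q\nabla\tau$ of Eq. (4), and it carries the entire Marangoni stress.

### C. Proof of convergence

It suffices to show that every sequence $\epsilon\to0$ has a subsequence with the stated properties. Constants $c,C>0$ may depend on $\Omega$, $\tau$, $\mathrm{Re}$ and the smooth solution, but not on $\epsilon$ or $t$. We often drop the index $\epsilon$.

#### 1. Comparison fields

Let $z(x,t)$ be the signed distance to $\Sigma(t)$ in the metric $m^2dx^2$, so that $|\nabla z|=m$. (A one-dimensional version of this coordinate is used in Ref. [3].) Fix $\ell$ such that $\{|z|<4\ell\}$ is a smooth tubular neighborhood that avoids the plates.

Take smooth cutoffs $\beta,\gamma$ with values in $[0,1]$. The first equals 1 near zero and is supported in $(-\ell,\ell)$. The second equals 1 on $[-2\ell,2\ell]$ and is supported in $(-3\ell,3\ell)$. Let $s$ be a smooth, odd, nondecreasing function of $z$, equal to $z$ for $|z|\le\ell$ and constant for $z\ge2\ell$. Define

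$$\xi=\beta(z)\frac{\nabla z}{m},\qquad B=-\gamma(z)\,\partial_tz\,\frac{\nabla z}{m^2},\qquad k=-\frac{\nabla\cdot(\sigma\xi)}{2m}.$$

On $\Sigma$ we have $\xi=n$, $B=Vn$ and $k=\bar\mu$. Hence there are smooth functions $c_0,c_1$ with

$$\bar\mu=k+(c_0+c_1\bar\chi)s.\tag{10}$$

For $|z|\le2\ell$ we have $(\partial_t+B\cdot\nabla)z=0$. Thus $s$ and $|\xi|$ are transported by $B$, and

$$\partial_t\xi_i+B\cdot\nabla\xi_i+(a\cdot B)\xi_i+\xi\cdot\partial_iB=0,\qquad \xi\otimes\xi:\nabla B+|\xi|^2a\cdot B=0.\tag{11}$$

The first identity comes from differentiating the equation for $z$. The second is its scalar product with $\xi$.

For a function $\chi$ with values $\pm1$, let $\mathcal B=\int m(\bar\chi-\chi)s=\int m|\chi-\bar\chi||s|$. Then

$$\int|\chi-\bar\chi||g|\le C\sqrt{\mathcal B}\,\|g\|_{H^1}.\tag{12}$$

Indeed, on each normal geodesic segment $|z|<\ell$ one has $(\int|\chi-\bar\chi|\,dz)^2\le C\int|\chi-\bar\chi||z|\,dz$ and $\sup g^2\le C\int(g^2+|\partial_zg|^2)\,dz$. Elsewhere $|s|\ge\ell$.

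Set $N=bP$. The relative energy is $\mathcal E_\epsilon=\int\lambda_\epsilon$, where

$$\lambda_\epsilon=e-\xi\cdot N=\tfrac12|P-b\xi|^2+\tfrac12b^2(1-|\xi|^2).$$

Since $0\le\lambda_\epsilon\le2e$, it follows that

$$\Pi=(\xi\cdot N)(I-\xi\otimes\xi)+O(\sqrt{e\lambda_\epsilon}),\qquad 2e+b^2=3\,\xi\cdot N+O(\sqrt{e\lambda_\epsilon}).\tag{13}$$

#### 2. Estimates at a fixed time

With $\Psi(u)=\int_0^u|1-y^2|\,dy/\sqrt2$ one has

$$N=m^3\nabla\Psi(u)+\sqrt\epsilon\,b\,u\nabla m,\qquad|N|\le e.\tag{14}$$

This gives the usual compactness [16]. Any sequence of bounded free energy has a subsequence along which $\varphi\to m\chi$ in $L^4$ and $N\to\frac\sigma2\nabla\chi$ as distributions, where $\chi=\pm1$ has bounded variation. We write $\nabla\chi=n_\chi|\nabla\chi|$, and $\Gamma\subset\bar\Omega$ for the support of this measure.

The first two lemmas concern fields with

$$E_\epsilon\le\Lambda,\qquad\Big|\int\varphi\Big|\le\int m-\Lambda^{-1}.\tag{15}$$

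In them $\epsilon$ is small, the constants depend on $\Lambda$, and $\kappa_\epsilon=1+\|\nabla\mu\|$.

**Lemma 1.** *We have $\|\mu\|_{H^1}\le C\kappa_\epsilon$. If $\epsilon\kappa_\epsilon^2\le1$, then $|\varphi|+\epsilon|\nabla\varphi|\le C$ and*

$$\int g^2e\le C\kappa_\epsilon\|g\|_{H^1}^2\qquad\text{for all }g\in H^1.\tag{16}$$

**Lemma 2.** *Suppose that $\kappa_\epsilon\le\kappa_0$, $\varphi\to m\chi$, and $e\,dx\rightharpoonup\nu$ on $\bar\Omega$. Then $\nu\ge\frac\sigma2|\nabla\chi|$. There are $c,r_1>0$, depending on the sequence only through $\Lambda$ and $\kappa_0$, such that*

$$\nu(B_r(y))\ge cr^2\qquad\text{for }y\in\Gamma,\ r\le r_1.\tag{17}$$

For such a measure,

$$\lambda:=\nu-\tfrac\sigma2\,\xi\cdot\nabla\chi\ \ge\ \tfrac\sigma4|n_\chi-\xi|^2|\nabla\chi|.\tag{18}$$

**Lemma 3.** *In the situation of Lemma 2 there is a Lipschitz function $\rho$ that vanishes on $\Gamma$ and satisfies $\|\rho-s\|_{H^1}^2\le C(\kappa_0)\,(\lambda(\bar\Omega)+\mathcal B)$.*

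#### 3. Energy bound

Let $\mathcal F_\epsilon=E_\epsilon+\frac{\mathrm{Re}}2\|v\|^2$. Choose $\Lambda$ so that the corresponding energy of the smooth solution never exceeds $\Lambda-2$. Both phases are present and $\int\varphi$ is conserved, so we may also assume the second condition in (15).

The energy is not dissipated when $\theta=1$, because $q\nabla\tau$ does work. However, as long as $E_\epsilon\le\Lambda$,

$$\Big|\int q\,v\cdot\nabla\tau\Big|\le C\sqrt{\kappa_\epsilon}\,\|\nabla v\|+C\kappa_\epsilon\|v\|.$$

If $\epsilon\kappa_\epsilon^2\le1$, this follows from (5) and Lemma 1. Otherwise it follows from $\|q\|\le C\epsilon^{-1/2}\le C\kappa_\epsilon$. Adding (7) to Leray's inequality from a starting time $t'$ gives

$$\mathcal F_\epsilon(t)+\frac12\int_{t'}^t\left(\|\nabla\mu\|^2+\|\nabla v\|^2\right)\le\mathcal F_\epsilon(t')+C\int_{t'}^t(1+\mathcal F_\epsilon).$$

Since $E_\epsilon$ is continuous, Gronwall's inequality gives a time $t_*>0$, independent of $\epsilon$, with the following property. If $\mathcal F_\epsilon(t')\le\Lambda-1$, then on $[t',t'+t_*]$ we have $\mathcal F_\epsilon\le\Lambda$ and the integrated dissipation is bounded.

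Below we prove the theorem on any interval $[0,T']\subset[0,T]$ on which these bounds hold. Its conclusion gives $\mathcal F_\epsilon(t')\le\Lambda-1$ for small $\epsilon$, at starting times $t'$ arbitrarily close to $T'$. The bounds then extend to $T'+t_*/2$, and $T$ is reached in finitely many steps.

#### 4. Passage to the limit

The derivative $\partial_t\varphi_\epsilon$ is bounded in $L^2(H^1)'$, and $E_\epsilon$ has bounded variation by (7). Along a subsequence, therefore:

- $\varphi_\epsilon\to m\chi$ in $C^0L^4$, and $E_\epsilon(t)\to E(t)$ for every $t$;
- $\mu_\epsilon\rightharpoonup\mu$ and $v_\epsilon\rightharpoonup v$ in $L^2H^1$;
- $\|\nabla\mu_\epsilon(t)\|\rightharpoonup K(t)$ in $L^2(0,T')$.

Put $\kappa=1+K$. Lower semicontinuity and Fatou's lemma, applied on arbitrary measurable sets of times, give for almost every $t$

$$\|\nabla\mu\|\le K,\qquad\|\mu\|_{H^1}\le C\kappa,\qquad\liminf_{\epsilon\to0}\kappa_\epsilon\le\kappa.\tag{19}$$

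Also $\mathcal E_\epsilon(t)\to\mathcal E(t):=E(t)-\int m\chi k$, boundedly and for every $t$. We set

$$\mathcal H=\mathcal E+\mathcal B,\qquad U=v-\bar v.$$

The hypotheses give $\mathcal H(0)=0$.

Up to the gradient $\nabla(\mu\varphi)$, write $f_\epsilon=F^1_\epsilon+F^2_\epsilon+\mathcal R_\epsilon$. At times when $\epsilon\kappa_\epsilon^2\le1$ we take, according to (5),

$$F_\epsilon^1=-\varphi(\nabla\mu+\theta\mu a),\qquad F_\epsilon^2=3\theta a\,\xi\cdot N,$$

$$\mathcal R_\epsilon=\theta a\left[2e+b^2-3\xi\cdot N-\epsilon\nabla\cdot(\varphi\nabla\varphi)\right].$$

At the other times we take $F^1_\epsilon=-\varphi\nabla\mu+\theta q\nabla\tau$ and $F^2_\epsilon=\mathcal R_\epsilon=0$. These times have measure $O(\epsilon)$, and $\|q\|\le C\kappa_\epsilon$ there, so their contribution tends weakly to zero.

Now $F^1_\epsilon$ converges weakly in $L^2L^{4/3}$. By (14) and the bound on $|\varphi|$, $F^2_\epsilon$ converges strongly in $L^2H^{-1}$. The sum of the limits is

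$$F=-m\chi(\nabla\mu+\theta\mu a)+\tfrac\theta2(\xi\cdot\nabla\chi)\nabla\sigma.\tag{20}$$

The same expression $\bar F$, formed from the smooth solution, equals $\bar f$ up to a gradient. By (13) and (16),

$$\|\mathcal R_\epsilon\|_{H^{-1}}^2\le C(\kappa_\epsilon\mathcal E_\epsilon+\epsilon).\tag{21}$$

Hence $\mathcal R_\epsilon\rightharpoonup\mathcal R$, with $\int_0^t\|\mathcal R\|_{H^{-1}}^2\le C\int_0^t\kappa\mathcal E$. The Aubin–Lions lemma gives $v_\epsilon\to v$ in $L^2L^4$, and $v$ solves (2) with force $F+\mathcal R$. The limits of (1) and (7) are

$$\frac d{dt}\int m\chi g=\int m\chi\,\partial_tg+\int(m\chi v-\nabla\mu)\cdot\nabla g\qquad(g\text{ smooth}),\tag{22}$$

$$E(t)\le E(0)+\int_0^t\Big(-K^2+\int m\chi v\cdot\nabla\mu\Big).\tag{23}$$

We next use (6) twice. First take $X=B$, and insert

$$P\otimes P=N\otimes\xi+\xi\otimes N-b^2\xi\otimes\xi+O(\lambda_\epsilon).$$

The terms in $b^2$ cancel up to $O(\lambda_\epsilon)$ by the second identity in (11). This cancellation is the reason for using the metric $m^2dx^2$. What remains is

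$$\Pi:\nabla B+(2e+b^2)a\cdot B=N\cdot Q+O(\lambda_\epsilon),$$

$$Q=(\nabla\cdot B+2a\cdot B)\xi-(\nabla B+\nabla B^{T})\xi .$$

With $\Xi=\sigma\xi$, the first identity in (11) gives $\sigma Q=\partial_t\Xi+B\cdot\nabla\Xi+\Xi\,\nabla\cdot B-\Xi\cdot\nabla B$. Therefore $-\frac12\nabla\cdot(\sigma Q)=m\partial_tk+\nabla\cdot(mkB)$. The last term in (6) is $O(\sqrt\epsilon)$. Passing to the limit against test functions of time, we obtain for almost every $t$

$$\int m\chi\,\partial_tk=\int\chi\,\nabla\cdot\big(mB(\mu-k)\big)+O(\mathcal E).\tag{24}$$

Second, take $X=\xi$ and use (13). This gives $\int\chi\nabla\cdot(m\mu\xi)=\int\chi\,\omega_0+O(\sqrt{\mathcal E})$, with the smooth function

$$\omega_0=-\tfrac12\nabla\cdot\big(\sigma\xi\,[(I-\xi\otimes\xi):\nabla\xi+3a\cdot\xi]\big).$$

The smooth solution satisfies this relation without error, both sides being $\int_\Sigma(\sigma\nabla\cdot n+\partial_n\sigma)$. Subtracting and using (12),

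$$\int\chi\,\nabla\cdot\big(m\xi(\mu-\bar\mu)\big)=O(\sqrt{\mathcal H}).\tag{25}$$

#### 5. The interface

Define the linear functional

$$\mathcal J(g)=\int(m\chi v-\nabla\mu)\cdot\nabla g-\int\chi\,\nabla\cdot(mBg),\qquad g\in H^1 .$$

By (8), the same functional formed from the smooth solution vanishes identically. Equation (22) with $g=s$ then gives $d\mathcal B/dt=-\mathcal J(s)+O(\mathcal B)$. Combining this with (22) for $g=k$, (23) and (24), we find

$$\mathcal H(t)\le\int_0^t\Big[\|\nabla\mu\|^2-K^2+\mathcal J(\mu-k-s)+C\mathcal H\Big].\tag{26}$$

The gradients of $\mu$ and $\bar\mu$ jump on different surfaces, so we measure their difference by

$$J=\nabla(\mu-\bar\mu)-(\chi-\bar\chi)\nabla(c_1s),\qquad\mathcal D=\|J\|^2+\|\mu-\bar\mu\|^2\le C\kappa^2 .$$

We shall show that

$$\mathcal H(t)+c\int_0^t\mathcal D\le C\int_0^t\left(\mathcal H+\|U\|^2\right).\tag{27}$$

*Times of large dissipation.* The integrand of (26) is at most $-K^2+C\kappa$. We can therefore fix $K_0$ such that it is at most $-c\mathcal D$ whenever $K>K_0$.

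*Locality.* For almost every $t$, $\mathcal J(g)=0$ for all Lipschitz $g$ that vanish on $\Gamma(t)$. To see this, fix a ball and a smooth $g(x)$ supported in it. At times when the ball misses $\Gamma(t)$, the absolutely continuous function $\int m\chi g$ takes one of the two values $\pm\int mg$. Its derivative, which is the first term of $\mathcal J(g)$, vanishes at almost all such times. So does the second term.

Apply this to a countable base of balls and countable dense sets of functions $g$. A partition of unity gives the claim for $g$ vanishing near $\Gamma(t)$, and approximation in $H^1$ gives it in general.

*The remaining times.* Fix a time with $K\le K_0$. By (19) there is a further subsequence, depending on $t$, with $\kappa_\epsilon(t)\le K_0+2$. Lemma 2 gives a measure $\nu$ of mass $E(t)$, so that $\lambda(\bar\Omega)=\mathcal E(t)$. We use $\nu$ only to obtain two facts about $\chi(t)$. The first is the existence of $\rho$ in Lemma 3. The second follows from (16) and (18): for smooth $g$,

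$$\int|g|\,|n_\chi-\xi|\,d|\nabla\chi|\le C\sqrt{\mathcal E}\,\|g\|_{H^1}.\tag{28}$$

Subtracting from $\mathcal J$ its smooth counterpart gives

$$\mathcal J(g)=\int(m\chi U-J)\cdot\nabla g+\int(\chi-\bar\chi)\big[Y\cdot\nabla g-g\nabla\cdot(mB)\big],$$

where $Y=m(\bar v-B)-\nabla(c_1s)$. This field is Lipschitz, and $Y\cdot n=0$ on $\Sigma$ by (10) and the last condition in (8). It therefore differs by $O(|s|)$ from

$$Y'=\gamma(z)\big[Y-(Y\cdot\nabla z)\nabla z/m^2\big],$$

which is orthogonal to $\xi$. Integration by parts gives

$$\int(\chi-\bar\chi)Y'\cdot\nabla g=-\int(\chi-\bar\chi)\,g\,\nabla\cdot Y'-\int g\,Y'\cdot(n_\chi-\xi)\,d|\nabla\chi| .$$

By (12), (28) and $\|(\chi-\bar\chi)s\|^2\le C\mathcal B$, we conclude that for all $g\in H^1$

$$\mathcal J(g)=\int(m\chi U-J)\cdot\nabla g+O\big(\sqrt{\mathcal H}\,\|g\|_{H^1}\big).\tag{29}$$

Now choose

$$g=\mu-k-s-(c_0-1+c_1\chi)\rho .$$

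The last term is Lipschitz and vanishes on $\Gamma$, because $\rho$ has these properties and $\chi$ is locally constant off $\Gamma$. By locality, $\mathcal J(\mu-k-s)=\mathcal J(g)$. By (10) and Lemma 3,

$$\|g-(\mu-\bar\mu)\|+\|\nabla g-J\|\le C\sqrt{\mathcal H}.\tag{30}$$

Hence (29) yields

$$\mathcal J(g)\le-\|J\|^2+C\big(\|U\|+\sqrt{\mathcal H}\big)\big(\sqrt{\mathcal D}+\sqrt{\mathcal H}\big).\tag{31}$$

It remains to bound the mean $g_0$ of $g$. By (12), (25) and (30), $\int\chi\nabla\cdot(m\xi g)=O(\sqrt{\mathcal H})$. Also $\int\chi\nabla\cdot(m\xi)=-2\int_\Sigma m+O(\sqrt{\mathcal H})$, and $|g_0|\le C$ because $K\le K_0$. Poincaré's inequality then gives $|g_0|\le C(\|\nabla g\|+\sqrt{\mathcal H})$. Therefore $\mathcal D\le C(\|J\|^2+\mathcal H)$. Together with (31) and $\|\nabla\mu\|\le K$, this proves (27).

#### 6. The velocity

From (20) and (12), for $\zeta\in H^1_0$,

$$|\langle F-\bar F,\zeta\rangle|\le C\sqrt{\mathcal D}\,\|\zeta\|_{H^1}+C\min\big\{\mathcal B^{1/4}\|\zeta\|_{H^1},\ \mathcal B^{1/2}\|\zeta\|_{H^2}\big\}.\tag{32}$$

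The minimum bounds $\int|\chi-\bar\chi|(|\zeta|+|\nabla\zeta|)$. The power $1/4$ is too weak to close a single energy estimate, so we use both bounds.

Since $\bar v$ is Lipschitz in space and time, it is an admissible test function in (2). With $U_\epsilon=v_\epsilon-\bar v$, Leray's inequality gives in the usual way

$$\frac{\mathrm{Re}}2\|U_\epsilon(t)\|^2+\int_0^t\|\nabla U_\epsilon\|^2\le o(1)+\int_0^t\Big(C\|U_\epsilon\|^2+\langle f_\epsilon-\bar f,U_\epsilon\rangle\Big).\tag{33}$$

We absorb the term in $\mathcal R_\epsilon$ by (21) and Young's inequality. The terms in $F^1_\epsilon$ and $F^2_\epsilon$ converge, each being the product of a weakly and a strongly convergent factor. The first bound in (32) and Gronwall's inequality give

$$\mathcal Y(t):=\operatorname*{ess\,sup}_{(0,t)}\|U\|^2+\int_0^t\|\nabla U\|^2\le C\int_0^t\big(\mathcal D+\kappa\sqrt{\mathcal H}\big).\tag{34}$$

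Next let $\zeta$ solve the steady no-slip Stokes problem with force $U$, so that $\|\zeta\|_{H^2}\le C\|U\|$. Put $Z=\|\nabla\zeta\|^2$. We have $\|U\otimes U\|_{L^{6/5}}\le C\|U\|\|\nabla U\|$, which is square integrable in time. Hence $\zeta$ is an admissible test function in the equation for $U$:

$$\frac{\mathrm{Re}}2\frac{dZ}{dt}+\|U\|^2=\mathrm{Re}\int(U\otimes U+U\otimes\bar v+\bar v\otimes U):\nabla\zeta+\langle F-\bar F+\mathcal R,\zeta\rangle .$$

By the second bound in (32), the right side is at most

$$\tfrac12\|U\|^2+C\Big(\|U\|^2\|\nabla U\|^2+Z+\sqrt{\mathcal DZ}+\mathcal B+\|\mathcal R\|_{H^{-1}}^2\Big).$$

Since $Z(0)=0$, it follows that

$$Z(t)+\int_0^t\|U\|^2\le C\,\mathcal Y(t)^2+C\int_0^t\big(Z+\sqrt{\mathcal DZ}+\kappa\mathcal H\big).\tag{35}$$

The weak estimate (34) thus enters only through its square. Add a large multiple of (35) to (27), absorb $\sqrt{\mathcal DZ}$, and insert (34). The result is

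$$(\mathcal H+Z)(t)+\int_0^t\mathcal D\le C\int_0^t\kappa^2(\mathcal H+Z)+C_1\Big(\int_0^t\mathcal D\Big)^2.$$

Here $\kappa^2$ is integrable. On any initial interval where $\int_0^t\mathcal D\le1/(2C_1)$, Gronwall's inequality gives $\mathcal H=Z=\int_0^t\mathcal D=0$. By continuity of $\int_0^t\mathcal D$, this holds on all of $[0,T']$.

Therefore $\chi=\bar\chi$, $\mu=\bar\mu$, $v=\bar v$, $\mathcal E=0$ and $\mathcal R=0$. Inequality (33) now gives strong convergence of the velocity. Convergence of the force follows from (20), and that of the energy and stress from $\mathcal E=0$ and (13). This proves the theorem. ∎

## III. THERMO-CAPILLARY MOTION OF LAYERS AND DROPS

A flat interface shows that the two forces lead to different flows. Let $\tau=\tau(x_1)$ be nonconstant, and let $\Sigma=\{x_3=0\}$.

For $\theta=0$, the fields $\bar v=0$ and $\bar\mu=0$ solve the limit problem. Start the fluid from rest with $\varphi=m\tanh(s/\sqrt2\epsilon)$, which satisfies the hypotheses of the theorem. Then $v_\epsilon\to0$ on every finite time interval, although the surface tension varies along the interface. This is a counterexample to the tangential force law stated in Ref. [2].

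For $\theta=1$, consider the steady two-dimensional Navier–Stokes problem in $0<x_3<L$, with no slip at the top and

$$\bar v_3=0,\qquad2\,\partial_3\bar v_1=-\partial_1\sigma\qquad\text{at }x_3=0 .$$

The standard Galerkin construction and elliptic regularity give a smooth solution, which is nonzero. Solve $\nabla^2\bar\mu=\bar v\cdot\nabla m$ with $\bar\mu=0$ at $x_3=0$ and no flux at the top. Extend $\bar v_1$ and the pressure evenly in $x_3$, and $\bar v_3$ and $\bar\mu$ oddly. This is a smooth steady solution of the limit problem. By the theorem, the model with $\theta=1$ reproduces this Marangoni convection on every finite time interval.

We next compute the drift of a $(+)$ drop of radius $R$. This is a perturbative calculation within the limit equations, for an unbounded fluid and to first order in a uniform gradient $G=\nabla\sigma$. Inertia and the source $\bar v\cdot\nabla m$ are of second order.

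With $n=-e_r$ and $\sigma/m\propto\sigma^{2/3}$, Eq. (8) gives on the surface

$$\bar\mu=\mu_0+\frac{7}{6m}\,G\cdot e_r ,$$

where $\mu_0$ is constant. The harmonic extension has $[\partial_n\bar\mu]=-7\,G\cdot e_r/(2mR)$. Diffusion therefore moves the drop relative to the fluid with velocity $-7G/(4\tau R)$.

Up to gradients, the force (9) is a surface force of density

$$G-3(G\cdot e_r)e_r\quad(\theta=1),\qquad-\tfrac73(G\cdot e_r)e_r\quad(\theta=0).$$

By Stokes' drag law, the density $G$ translates the sphere with velocity $2RG/3$. By the Hadamard–Rybczynski law at equal viscosities, the density $(G\cdot e_r)e_r$ translates it with velocity $4RG/15$. The drift velocities are thus

$$V_{\theta=1}=-\Big(\frac{2R}{15}+\frac7{4\tau R}\Big)\nabla\sigma,\qquad V_{\theta=0}=-\Big(\frac{28R}{45}+\frac7{4\tau R}\Big)\nabla\sigma.\tag{36}$$

For large drops the first is the result of Young, Goldstein and Block [17]. The second is larger by the factor $14/3$. Both are then proportional to the radius and to the gradient, so that scaling cannot by itself establish the presence of a Marangoni stress.

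The mesoscopic force found in Ref. [3] is, for the quartic free energy, exactly $-\nabla\sigma$ per unit area. It is therefore of leading order and cancels the tangential force, in agreement with (9). That work holds the miscibility gap constant along the interface, which leads to the coefficient $4/5$ in place of $28/45$.

## IV. PHASE SEPARATION IN A TEMPERATURE GRADIENT

During coarsening, domains merge and no smooth solution is available. For $\theta=0$ the absence of a Marangoni stress persists nevertheless.

Take any initial data of bounded kinetic energy that satisfy (15). Since $\mathcal F_\epsilon$ is dissipated, the bounds of Section II C 3 hold for all time. The extraction of $\chi$, $\mu$ and $v$ in Section II C 4 needs no comparison solution, and $F^2_\epsilon=\mathcal R_\epsilon=0$. Every limit velocity therefore solves the Navier–Stokes equation with the force

$$F=-m\chi\nabla\mu\in L^2(\Omega\times(0,T)),\qquad\text{for every }T.$$

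Such a force cannot sustain a jump in shear stress. Suppose the limit flow is piecewise smooth near a smooth piece of interface, with signed Euclidean distance $d$. Test the momentum equation with $\nabla\times(\delta\,\psi(d/\delta)A)$, where $A$ is a smooth localized field, $\psi$ has compact support, $\psi(0)=0$ and $\psi'(0)=1$. This test field is solenoidal, equals $n\times A$ on the interface, and has $L^2$ norm $O(\sqrt\delta)$. As $\delta\to0$ all bulk terms vanish. Hence the tangential stress is continuous, whatever changes of topology have occurred earlier.

## V. CONCLUSIONS

We have proved that Model H in an imposed temperature field converges to the moving boundary problem (8), (9). Local equilibrium of the interface, in the sense that $\mathcal E_\epsilon\to0$, is a consequence of the proof. The classical thermo-capillary stress is obtained when the force is the divergence of the capillary stress. With $\mu\nabla\varphi$ alone it is absent, and the first-order calculation shows that large drops migrate $14/3$ times too fast.

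The theorem has limits. As in Refs. [6,8,10], a smooth solution of the limit problem is a hypothesis; Section III gives examples, and local well-posedness at uniform temperature is treated in Ref. [18]. No rate of convergence is obtained. We have not treated vanishing mobility, the case $\mathrm{Re}=0$, contact lines, or a temperature advected by the flow. For $\theta=1$ the limit after a change of topology remains open.

## APPENDIX: ESTIMATES AT A FIXED TIME

Fix $r_0$ smaller than a quarter of the dimensions of the cell. Let $\eta$ be a smooth nonincreasing cutoff, equal to 1 on $[0,\frac12]$ and to 0 on $[1,\infty)$. For $y\in\bar\Omega$, let $y^*$ be its mirror image in the nearer plate. A radial field of range at most $r_0$ centered at $y$, plus the same field centered at $y^*$, is tangent to the plates.

### 1. Proof of Lemma 1

*The mean of $\mu$* (as in Ref. [7]). If the first assertion fails, there is a sequence $\epsilon\to0$ along which $|\int\mu|/\kappa_\epsilon\to\infty$ and $u\to\chi$. By (15), $\chi$ is not constant. Choose a smooth compactly supported $X$ with $\int\chi\nabla\cdot(mX)\ne0$. Then (6) and Poincaré's inequality give $|\int\mu|\le C\kappa_\epsilon$, a contradiction.

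*Pointwise bounds.* Let $\epsilon\kappa_\epsilon^2\le1$, and extend all fields by even reflection in the plates. Kato's inequality gives

$$(1-\epsilon^2\nabla^2)|\varphi|\le C+\epsilon|\mu| .$$

The Green function of $1-\epsilon^2\nabla^2$ has integral 1 and $L^{6/5}$ norm $O(\epsilon^{-1/2})$. Hence $|\varphi|\le C+C\sqrt\epsilon\,\|\mu\|_{L^6}\le C$.

In the variable $x/\epsilon$, the Laplacian of $\varphi$ is then bounded in $L^6$ on unit balls. So $\varphi$ is bounded in $C^{1,1/2}$ in that variable, and in particular $\epsilon|\nabla\varphi|\le C$.

*Energy near the wells* (compare Ref. [7]). For $0<\delta\le\frac12$, let $h$ be the continuous odd function equal to $u-1$ for $u\ge1-\delta$ and linear on $[\delta-1,1-\delta]$. Then $u(u^2-1)h\ge h^2/2$ and $|h-uh'|\le1$. On the middle interval $h'\ge-2\delta$.

Multiply the equation for $\mu$ by $m\,h(u)\,w$, with a weight $w\ge0$, and use $\nabla(mh)=h'\nabla\varphi+(h-uh')\nabla m$. The term in $\mu h$ is absorbed by Young's inequality, and we get

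$$\int_{|u|>1-\delta}|P|^2w\le2\delta\int_{|u|\le1-\delta}|P|^2w+C\epsilon\int\mu^2w+C\epsilon\int|\nabla\varphi|\,(w+|\nabla w|).\tag{A1}$$

*The trace inequality.* Put $r=|x-y|$, $e_r=(x-y)/r$ and $w=\eta(r/r_0)/r$. In (6) use the Morawetz multiplier [19] $X=\eta(r/r_0)e_r$, plus its mirror term. This is permitted because $\Pi$ is bounded and $\nabla X\in L^p$ for $p<3$. In three dimensions

$$\Pi:\nabla e_r=\frac{b^2+(P\cdot e_r)^2}{r},$$

which is nonnegative without any assumption on the profile. The mirror term has the same sign. All other terms in (6) are bounded by $C\kappa_\epsilon$, so that $\int b^2w\le C\kappa_\epsilon$.

Where $|u|\le\frac12$ we have $|P|^2\le C/\epsilon\le Cb^2$. Apply (A1) with $\delta=\frac12$. Its last two terms are bounded, because $w\in L^{3/2}$ and $\nabla w\in L^1$. It follows that

$$\sup_y\int\frac{e(x)}{|x-y|}\,dx\le C\kappa_\epsilon .$$

The Neumann Green function of $1-\nabla^2$ is at most $C/|x-y|$. By Schur's test, the operator $\sqrt e\,(1-\nabla^2)^{-1}\sqrt e$ has norm at most $C\kappa_\epsilon$ on $L^2$. This norm is the square of the norm of $\sqrt e\,(1-\nabla^2)^{-1/2}$, which proves (16). ∎

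### 2. Proof of Lemma 2

The argument adapts those of Refs. [7,20] to wells that vary in space. The inequality $\nu\ge\frac\sigma2|\nabla\chi|$ follows from $|N|\le e$. Let $S\ge0$ be a subsequential limit of the measures $P\otimes P\,dx$. We first show that $\operatorname{tr}S\le\nu$.

Magnify by $1/\epsilon$ about any sequence of points. A subsequence converges in $C^1_{\rm loc}$ to a bounded entire solution of $\nabla^2\varphi=\partial_\varphi W$ with constant $\tau$. Modica's theorem [21] states that such a solution satisfies $|\nabla\varphi|^2\le2W$. Hence $\epsilon(|P|^2-b^2)\le o(1)$ uniformly.

On $\{|u|\le1-\delta\}$ we have $\epsilon b^2\ge c\delta^2$, so the integral of $(|P|^2-b^2)_+$ over this set tends to zero. On the complement it is at most $C\delta+o(1)$, by (A1) with $w=1$. Since $\delta$ is arbitrary, $\operatorname{tr}S\le\nu$.

For $r\le r_0$ let

$$I(r)=\int\big[\eta(|x-y|/r)+\eta(|x-y^*|/r)\big]\,d\nu\ \le\ 2\nu(B_r(y)).$$

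In (6) take $X=(x-y)\,\eta(|x-y|/r)$, plus its mirror term. The left side is at most $C\int_{B_r(y)}(|\mu|+r|\nabla\mu|)\le Cr^{5/2}$. Because $S\ge0$, $\operatorname{tr}S\le\nu$ and $\eta'\le0$, the limit of $\int\Pi:\nabla X$ is at least $2I-rI'$. Therefore

$$2I-rI'\le CrI+Cr^{5/2},$$

and $e^{Cr}r^{-2}I(r)+C'\sqrt r$ is nondecreasing for a suitable $C'$.

At points of the reduced boundary of $\{\chi=1\}$, we have $\liminf_{r\to0}r^{-2}I\ge c$, with $c$ depending only on $\min\sigma$. This proves (17) at those points. They are dense in $\Gamma$, so (17) holds on $\Gamma$. ∎

### 3. Proof of Lemma 3

We use the slicing, approximate differentiability and maximal function theorems for functions of bounded variation [22]. The first part is a version of the standard Lipschitz approximation of geometric measure theory; see also Ref. [8].

Write $\mathcal H=\lambda(\bar\Omega)+\mathcal B$, and use normal coordinates $(y,z)\in\Sigma\times(-\ell,\ell)$. Their Jacobian is bounded above and below. Let $\omega$ be the projection onto $\Sigma$ of the part of $\lambda$ in this tube.

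For almost every $y$, the function $\chi(y,\cdot)$ has finitely many upward and downward jumps. Call their numbers $j_+(y)$ and $j_-(y)$; then $j_+\le j_-+1$. At downward jumps $n_\chi\cdot\xi\le0$, so (18) gives $j_-\,dy\le C\omega$. Since

$$\nu=\lambda+\tfrac\sigma2\,\xi\cdot\nabla\chi,\tag{A2}$$

the projection of $|\nabla\chi|$ from the tube is at most $C(\omega+j_+dy)\le C(\omega+dy)$.

Define the height $h_0(y)=-\frac12\int_{-\ell}^{\ell}\chi\,dz$. Its derivative involves only the part of $n_\chi$ orthogonal to $\nabla z$. That part is bounded by $|n_\chi-\xi|\le\delta+\delta^{-1}|n_\chi-\xi|^2$. Hence, as measures,

$$|\nabla h_0|\le C(\delta\,dy+\delta^{-1}\omega)\qquad\text{for }0<\delta\le1.\tag{A3}$$

Let $A$ be the set of Lebesgue points of $h_0$ at which $j_-=0$, $j_+=1$, and the maximal function of $\omega$ is at most 1. A segment without jumps contributes a fixed positive amount per unit area to $\mathcal B$. Together with the bound on $j_-$ and the weak maximal inequality, this gives $|\Sigma\setminus A|\le C\mathcal H$.

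By (A3) with $\delta=1$, the maximal function of $|\nabla h_0|$ is bounded on $A$. Thus $h_0$ is $C$-Lipschitz on $A$. Extend it to a $C$-Lipschitz function $h$ on $\Sigma$ with $|h|\le\ell$.

Almost everywhere on $A$, the density $\omega'$ of the absolutely continuous part of $\omega$ is at most 1. Optimizing (A3) over rational $\delta$ gives $|\nabla h|^2\le C\omega'$ there. For $y\in A$ we have $\chi=\operatorname{sgn}(z-h)$, so $\int_Ah^2\le C\mathcal B$. Consequently $\|h\|_{H^1(\Sigma)}^2\le C\mathcal H$.

Let $\Gamma_0$ be the graph of $h$ over $A$. By (A2),

$$\nu(\bar\Omega\setminus\Gamma_0)\le\lambda(\bar\Omega)+C\int_{\Sigma\setminus A}j_+\,dy\le C\mathcal H .$$

The function $\rho_0=s-\gamma(z)h(y)$ vanishes on $\Gamma_0$ and satisfies $\|\rho_0-s\|_{H^1}^2\le C\mathcal H$. Choose $C_0$ larger than its Lipschitz constant and than $\sup|\rho_0|/r_1$. Define

$$\rho=\operatorname{sgn}(\rho_0)\,\min\{|\rho_0|,\ 2C_0\operatorname{dist}(\cdot,\Gamma)\}.$$

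This function is $2C_0$-Lipschitz and vanishes on $\Gamma$.

Suppose $\rho(x)\ne\rho_0(x)$, and put $r=|\rho_0(x)|/C_0$. The ball $B_r(x)$ misses $\Gamma_0$, and it contains a ball of radius $r/2$ centered on $\Gamma$. By (17), $\nu(B_r(x)\setminus\Gamma_0)\ge cr^2\ge c'r^3$. Vitali's covering lemma then gives

$$|\{\rho\ne\rho_0\}|\le C\nu(\bar\Omega\setminus\Gamma_0)\le C\mathcal H .$$

Both functions and their gradients are bounded, so $\|\rho-\rho_0\|_{H^1}^2\le C\mathcal H$. ∎
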